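\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,eucal}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\del}{\operatorname{del}}

\title{Nested chain decomposition of normalized matching posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griggs conjectured in 1975 that every rank-unimodal poset with the normalized matching property can be partitioned into nested chains. We prove the conjecture for posets of rank at most three and disprove it in every higher rank. More precisely, we determine all the orderings of the rank numbers for which it holds.
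\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Every poset $\cP$ in this paper is finite and is divided into non-empty \emph{levels} $\cP_0,\dots,\cP_r$, so that each covering relation goes from one level to the next. We call $r$ the \emph{rank} of $\cP$ and $p_i=|\cP_i|$ its \emph{rank numbers}. The \emph{support} of a chain is the set of $i$ such that the chain meets $\cP_i$. A \emph{nested chain decomposition}, or \emph{nesting}, is a partition of $\cP$ into chains whose supports are totally ordered by inclusion. When the rank numbers are symmetric and unimodal, a nesting is the same thing as a symmetric chain decomposition.

For $X\subset\cP_i$, let $N(X)$ be the set of elements which cover some element of $X$. We say that $\cP$ is a \emph{normalized matching poset} if:
\[ \frac{|N(X)|}{p_{i+1}}\geq\frac{|X|}{p_i} \]
for all $i<r$ and all $X\subset\cP_i$. This condition is equivalent to the LYM inequality for $\cP$ \cite{Kl}.

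Anderson \cite{A} and Griggs \cite{G1} proved that a normalized matching poset with symmetric, unimodal rank numbers has a symmetric chain decomposition. These hypotheses pass to quotients by free group actions, so the theorem applies, for instance, to the non-constant binary necklaces of prime length. For necklaces in general, symmetric chain decompositions were constructed by Jordan \cite{J} and Dhand \cite{D}, following Griggs--Killian--Savage \cite{GKS}. All of these arguments use rank symmetry. Griggs conjectured that for normalized matching posets it is unnecessary: every normalized matching poset with unimodal rank numbers should have a nesting (see \cite{G2,HLS,ENSST}). The conjecture is also stated without unimodality, and in that form it holds in rank two \cite{W}. In the unimodal case of rank three, it was proved for various families of rank numbers by Hsu--Logan--Shahriari \cite{HLS}, and for width at most $11$ by Escamilla--Nicolae--Salerno--Shahriari--Tirrell \cite{ENSST}.

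Given a unimodal sequence $q_0\leq\dots\leq q_k\geq\dots\geq q_r$, we write:
\[ \cL=\{q_0,\dots,q_k\}\quad\text{and}\quad\cR=\{q_k,\dots,q_r\} \]
for the sets of values on the two sides of the peak. We call the sequence \emph{interlaced} if there exist $u\in\cL$ and $v\in\cR$, both larger than $\max(q_0,q_r)$, such that the closed interval between $u$ and $v$ contains no element of $\cL\cap\cR$. The simplest example is $(1,3,4,2,1)$. We will show that this condition decides the conjecture.

\begin{thm}\label{Main}
Let $(q_0,\dots,q_r)$ be a unimodal sequence of positive integers.

(1) If the sequence is not interlaced, then every normalized matching poset with these rank numbers has a nesting.

(2) If it is interlaced, then there is a normalized matching poset with no nesting whose rank numbers satisfy $p_i\leq p_j\iff q_i\leq q_j$.

In particular, the conjecture of Griggs for unimodal posets is true in rank at most three and false in every rank greater than three.
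\end{thm}

A symmetric sequence has $\cL=\cR$, so part (1) contains the Anderson--Griggs theorem. Our basic counterexample has the log-concave rank numbers $(60,84,90,75,60)$. It is the quotient of a nested normalized matching poset by a free action of $\bZ_2$. Thus the question about quotients which motivates \cite{D} has a negative answer for nested chains. We also show that without unimodality the conjecture already fails in rank three.

The argument runs as follows. Part (1) reduces to the case where the rank numbers increase until the last step and then drop to their initial value. In this case we have to find disjoint maximal chains whose edges extend to complete matchings between the increasing levels. We may assume that consecutive levels are joined by forests. We show that the extendable edge sets of a forest form a vertex decomposable complex, provided that several edges are allowed to share their lower end. This lets us carry a homological form of the normalized matching property down the poset one level at a time. At the bottom level it becomes the hypothesis of the topological Hall theorem.

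For part (2), we join the two largest levels by paths. A matching of a path is determined by the one vertex it omits. The two extreme levels will require this vertex to be the midpoint in at least a third of the paths, while the remaining level will allow this in at most a sixth of them. All other interlaced orderings are obtained by perturbing many copies of this example.

\section{Generalities on nestings and matchings}

We first record the supports which occur in a nesting.

\begin{lem}\label{Supports}
The chains of a nesting can be numbered $1,\dots,\max_i p_i$ so that chain number $t$ has support $\{i\mid p_i\geq t\}$. If the rank numbers are unimodal, then all of these chains are saturated.
\end{lem}

\begin{proof}
Number the chains in order of decreasing support. The chains meeting $\cP_i$ form an initial segment, and there are $p_i$ of them. For a unimodal sequence, each set $\{i\mid p_i\geq t\}$ is an interval.
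\end{proof}

Let $G$ be a bipartite graph with non-empty sides $B$ and $C$, and let $N(X)$ denote the set of neighbors of $X$. We call $G$ \emph{normalized} if $|N(X)|/|C|\geq|X|/|B|$ for all $X\subset B$. The following facts are standard (cf.\ \cite{Kl,HLS}).

\begin{lem}\label{Normalized}
(1) The graph $G$ is normalized if and only if its edges have non-negative weights which sum to $1/|B|$ at each vertex of $B$ and to $1/|C|$ at each vertex of $C$.

(2) A normalized graph has a normalized spanning forest.

(3) A normalized graph has a matching which covers its smaller side.
\end{lem}

\begin{proof}
(1) Given such weights, compare the total weight at $X$ with the total weight at $N(X)$. Conversely, replace each vertex of $B$ by $|C|$ copies and each vertex of $C$ by $|B|$ copies. By Hall's theorem, the resulting graph has a perfect matching. Weight each edge of $G$ by the number of its copies in this matching, divided by $|B||C|$.

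(2) Choose weights as in (1) with as few positive edges as possible. If these edges contained a cycle, we could alternately add and subtract a constant around it until one more weight vanished.

(3) By (1), the definition is symmetric in $B$ and $C$. Now apply Hall's theorem to the smaller side.
\end{proof}

\begin{rmk}\label{Examples}
It follows that a normalized graph has no isolated vertices, and that the dual of a normalized matching poset is again one. Complete bipartite graphs are normalized. So is the incidence graph between the $n$ edges and the $n+1$ vertices of a path, since any $t\geq1$ edges have at least $t+1$ ends. Finally, a disjoint union of normalized graphs with the same ratio $|B|/|C|$ is normalized.
\end{rmk}

All simplicial complexes below are finite and contain the empty face. A \emph{facet} is a maximal face. We use reduced homology with coefficients in $\bZ_2$, and we define:
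\[ \eta(K)=\min\{j\geq0\mid\tilde H_{j-1}(K)\neq0\} \]
with $\eta(K)=\infty$ if there is no such $j$. For example, a join of $m$ non-empty discrete sets is contractible or is homotopy equivalent to a wedge of $(m{-}1)$-spheres, so it has $\eta\geq m$. The Mayer--Vietoris sequence gives:
\begin{equation}\label{MV}
\eta(K\cup K')\geq\min\{\eta(K),\ \eta(K'),\ \eta(K\cap K')+1\}.
\end{equation}
If the vertices of $K$ are colored by a set $A$ and $X\subset A$, let $K[X]$ be the subcomplex induced on the vertices with colors in $X$. The next statement is the topological Hall theorem of Aharoni and Haxell \cite{AH}, in the homological form due to Meshulam \cite{M}. We include the short proof.

\begin{lem}\label{Hall}
If $\eta(K[X])\geq|X|$ for all $X\subset A$, then $K$ has a face with exactly one vertex of each color.
\end{lem}

\begin{proof}
Let $z_\emptyset$ be the empty face, regarded as a simplicial chain of degree $-1$. By induction on $|X|$, choose a simplicial chain $z_X$ of degree $|X|-1$ in $K[X]$ such that:
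\[ \partial z_X=\sum_{x\in X}z_{X\setminus\{x\}}. \]
This is possible because the right hand side is a cycle and $\tilde H_{|X|-2}(K[X])=0$. The coloring is a simplicial map to the simplex on $A$, and it sends $z_X$ either to $0$ or to the face $X$. Taking boundaries, we see by induction that the image is $X$. Hence some face in $z_A$ is mapped bijectively onto $A$.
\end{proof}

\section{Assignment complexes}

If $e$ is a vertex of a complex $\Lambda$, its deletion and link are:
\[ \del(e)=\{F\in\Lambda\mid e\notin F\},\qquad \lk(e)=\{F\in\del(e)\mid F\cup\{e\}\in\Lambda\}. \]
We define \emph{decomposable} complexes recursively by three rules:

(i) The complex $\{\emptyset\}$ is decomposable.

(ii) A cone over a decomposable complex is decomposable.

(iii) If $\Lambda$ has a vertex $e$ such that $\del(e)$ and $\lk(e)$ are decomposable and no facet of $\del(e)$ lies in $\lk(e)$, then $\Lambda$ is decomposable.

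This is vertex decomposability in the non-pure sense of Bj\"orner and Wachs \cite{BW}. Let $\mu(\Lambda)$ denote the smallest cardinality of a facet of $\Lambda$. We will need a fiber lemma of the kind introduced by Quillen (see \cite{BWW}).

\begin{lem}\label{Fiber}
Let $\phi:K\to\Sigma$ be a simplicial map, where $\Sigma$ is decomposable, and let $0\leq\lambda\leq1$. Suppose that:
\[ \eta(\{\sigma\in K\mid\phi(\sigma)\subset F\})\geq\lambda|F| \]
for every $F\in\Sigma$. Then $\eta(K)\geq\lambda\,\mu(\Sigma)$.
\end{lem}

\begin{proof}
Consider pairs $(T,\Lambda)$, where $\Lambda$ is a decomposable complex, $T$ is a set disjoint from its vertices, and $T\cup F\in\Sigma$ for all $F\in\Lambda$. Put:
\[ K(T,\Lambda)=\{\sigma\in K\mid\phi(\sigma)\setminus T\in\Lambda\}. \]
We claim that:
\[ \eta(K(T,\Lambda))\geq\lambda(|T|+\mu(\Lambda)). \]
The lemma is the case $(\emptyset,\Sigma)$. We argue by induction on the construction of $\Lambda$. For $\Lambda=\{\emptyset\}$ the claim is our hypothesis. If $\Lambda$ is a cone over $\Lambda'$ with apex $e$, then $K(T,\Lambda)=K(T\cup\{e\},\Lambda')$ and $\mu(\Lambda)=\mu(\Lambda')+1$, so the claim follows.

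In the situation of rule (iii), every facet of $\del(e)$ is a facet of $\Lambda$. Thus $\mu(\del(e))\geq\mu(\Lambda)$, while $\mu(\lk(e))\geq\mu(\Lambda)-1$. We have:
\[ K(T,\Lambda)=K(T,\del(e))\cup K(T\cup\{e\},\lk(e)) \]
and the two pieces intersect in $K(T,\lk(e))$. By induction, each piece satisfies the required bound, and the intersection falls short of it by at most $\lambda\leq1$. Now apply \eqref{MV}.
\end{proof}

Let $G$ be a bipartite graph with sides $B$ and $C$, and let $R\subset B$. An \emph{assignment} for $(G,R)$ is a set of edges which meets each vertex of $C$ at most once and each vertex of $R$ at least once. Suppose that an assignment exists. For $X\subset B$, let $E(X)$ be the set of edges with an end in $X$, and define the \emph{assignment complex}:
\[ \Sigma(G,R,X)=\{F\subset E(X)\mid F\text{ is contained in an assignment for }(G,R)\}. \]

\begin{lem}\label{Forest}
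If $G$ is a forest, then $\Sigma=\Sigma(G,R,X)$ is decomposable.
\end{lem}

\begin{proof}
We use induction on the number of edges. If there are none, then $\Sigma=\{\emptyset\}$. For an edge $e=bc$ with $b\in B$ and $c\in C$, the assignments containing $e$ are obtained by adding $e$ to the assignments for $(G-c,R\setminus\{b\})$. When these exist, we write:
\[ \Sigma_e=\Sigma(G-c,R\setminus\{b\},X). \]
This complex is decomposable by induction.

Suppose first that there is an edge $e=bc$ such that $c$ is a leaf, or such that $b$ is a leaf belonging to $R$. Then the union of any assignment with $\{e\}$ is an assignment. So $\Sigma$ equals $\Sigma_e$ if $b\notin X$, and is a cone over $\Sigma_e$ if $b\in X$. Next, suppose that some edge has an end in $B\setminus(R\cup X)$. Removing this edge from $G$ does not change $\Sigma$, so again we are done.

We may therefore assume that no vertex of $C\cup R$ is a leaf, and that every non-isolated vertex of $B$ lies in $R\cup X$. Since $G$ is a forest, it has a leaf $b_0$, and necessarily $b_0\in X\setminus R$. Let $e=b_0c_0$ be its edge. Removing $e$ from an assignment leaves an assignment, so the faces of $\Sigma$ which avoid $e$ form the decomposable complex $\Sigma(G-e,R,X)$. If $e$ lies in no assignment, this is all of $\Sigma$. Otherwise it is $\del(e)$, and $\lk(e)=\Sigma_e$. It remains to show that every $F\in\lk(e)$ can be enlarged within $\del(e)$.

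Choose an assignment containing $F\cup\{e\}$, and let $H_0$ be the result of removing $e$. Suppose that we have found a path $b_0,c_0,\dots,b_t,c_t$ and an assignment $H_t\supset F$ which does not meet $c_t$. Since $c_t$ is not a leaf, it has a neighbor $b_{t+1}\neq b_t$. If $b_{t+1}\notin X$, then $b_{t+1}\in R$, so $H_t$ contains an edge $b_{t+1}c_{t+1}$, where $c_{t+1}\neq c_t$. This edge is not in $F$. Replacing it by $b_{t+1}c_t$ gives an assignment $H_{t+1}\supset F$ which does not meet $c_{t+1}$.

The walk constructed in this way never backtracks, so it remains a path in the forest $G$. The process must therefore stop with $b_{t+1}\in X$. At that point the edge $b_{t+1}c_t$ is not in $F\cup\{e\}$ and can be added to $H_t$. Hence $F\cup\{b_{t+1}c_t\}\in\del(e)$.
\end{proof}

\begin{lem}\label{Facets}
If $G$ is normalized and $|B|\leq|C|$, then for every $X\subset B$:
\[ \mu(\Sigma(G,B,X))\geq\frac{|C|}{|B|}\,|X|. \]
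\end{lem}

\begin{proof}
An assignment exists by Lemma \ref{Normalized}. Let $F$ be a facet, and let $Y$ be the set of its ends in $C$, so that $|Y|=|F|$. If $H$ is an assignment containing $F$, then $F=H\cap E(X)$. Thus $F$ meets every vertex of $X$, and $H$ contains a matching $\psi:B\setminus X\to C\setminus Y$.

Let $c\in N(X)\setminus Y$. There is no matching of $B\setminus X$ into $C\setminus(Y\cup\{c\})$, for otherwise we could enlarge $F$ by an edge from $X$ to $c$. By Hall's theorem, some $Z_c\subset B\setminus X$ has fewer than $|Z_c|$ neighbors outside $Y\cup\{c\}$. Since $\psi(Z_c)\subset N(Z_c)\setminus Y$, this forces:
\[ c\in N(Z_c)\setminus Y=\psi(Z_c). \]
Let $Z$ be the union of the sets $Z_c$. Then $N(X\cup Z)\subset Y\cup\psi(Z)$, and so:
\[ |F|+|Z|\geq\frac{|C|}{|B|}(|X|+|Z|)\geq\frac{|C|}{|B|}|X|+|Z|. \qedhere\]
\end{proof}

\begin{prop}\label{OneSided}
Let $\cP$ be a normalized matching poset of rank $r\geq2$ such that $p_r=p_0\leq p_1\leq\dots\leq p_{r-1}$. Then $\cP$ has a nesting.
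\end{prop}

\begin{proof}
Let $G_i$ be the graph of covering relations between $\cP_i$ and $\cP_{i+1}$. A nesting for a weaker order is a nesting of $\cP$, so by Lemma \ref{Normalized} we may assume that each $G_i$ is a forest.

Call a map $f_j:\cP_j\to\cP_{j-1}$ \emph{admissible} if $f_j(y)<y$ for all $y$ and, when $j<r$, it is surjective. For $0\leq i<r$, we define a complex $K_i$ whose vertices are chains $x_i<\dots<x_r$ with $x_j\in\cP_j$. A set of such chains is a face if there are admissible maps $f_{i+1},\dots,f_r$ such that every chain in the set satisfies:
\[ f_j(x_j)=x_{j-1}\quad\text{for all }i<j\leq r. \]
Color each chain by its least element. We will prove by downward induction on $i$ that:
\begin{equation}\label{Density}
\eta(K_i[X])\geq\frac{p_r}{p_i}\,|X|\quad\text{for all }X\subset\cP_i.
\end{equation}
A face of $K_{r-1}[X]$ is a set of edges from $X$ with distinct upper ends. So this complex is a join of $|N(X)|$ non-empty discrete sets, and \eqref{Density} follows from the normalized matching property.

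Now let $i<r-1$ and $\Sigma=\Sigma(G_i,\cP_i,X)$. The graph of an admissible map $f_{i+1}$ is an assignment for $(G_i,\cP_i)$. Conversely, each assignment extends to such a graph, because $G_i$ has no isolated vertices. Sending a chain to its first edge therefore defines a simplicial map:
\[ \phi:K_i[X]\to\Sigma. \]
Let $F\in\Sigma$, and let $Y$ be the set of upper ends of its edges. Each element of $Y$ lies on exactly one edge of $F$, and a single admissible map $f_{i+1}$ agrees with all of these edges. Hence removing the least element of each chain gives an isomorphism:
\[ \{\sigma\in K_i[X]\mid\phi(\sigma)\subset F\}\simeq K_{i+1}[Y]. \]
By induction, the hypothesis of Lemma \ref{Fiber} holds with $\lambda=p_r/p_{i+1}\leq1$. Combining that lemma with Lemmas \ref{Forest} and \ref{Facets}, we get:
\[ \eta(K_i[X])\geq\frac{p_r}{p_{i+1}}\cdot\frac{p_{i+1}}{p_i}\,|X| \]
which proves \eqref{Density}.

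Since $p_r=p_0$, Lemma \ref{Hall} applies to $K_0$. We obtain one maximal chain starting at each element of $\cP_0$, all compatible with the same admissible maps $f_1,\dots,f_r$. These chains are disjoint, since the maps recover the least element of a chain from any of its elements. In particular, they cover $\cP_r$. For $0<j<r$, choose a section $\cP_{j-1}\to\cP_j$ of the surjection $f_j$ which agrees with the maximal chains. These sections, together with the last edges of the maximal chains, partition $\cP$ into chains whose supports are $\{0,\dots,r\}$ or of the form $\{i,\dots,r-1\}$. This is a nesting.
\end{proof}

\section{Posets without a nesting}

Take six disjoint paths, each with vertices numbered $1,\dots,15$ and edges $e_j=\{j,j+1\}$ for $1\leq j\leq14$. Divide the edges of each path into two \emph{edge blocks} of size seven:
\[ S=\{e_1,\dots,e_6,e_8\}\quad\text{and}\quad T=\{e_7,e_9,\dots,e_{14}\}. \]
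Note that reversing the path exchanges $S$ and $T$. Divide the vertices into fifteen \emph{vertex blocks} of size six, as follows. Each path contributes the blocks $\{1,\dots,6\}$ and $\{10,\dots,15\}$. In addition, for each $j\in\{7,8,9\}$ the six vertices numbered $j$ form a block.

We define a poset $\cE$ of rank four. The level $\cE_1$ consists of the edges, the level $\cE_2$ consists of the vertices, and each edge is covered by its two ends. For each edge block, $\cE_0$ has five elements, each covered by all seven edges of the block. For each vertex block, $\cE_3$ has five elements, each covering all six vertices of the block, and $\cE_4$ has four elements, each covering these five. The rank numbers are:
\[ (n_0,\dots,n_4)=(60,84,90,75,60). \]
By Remark \ref{Examples}, $\cE$ is a normalized matching poset.

\begin{prop}\label{Counter}
The poset $\cE$ has no nesting.
\end{prop}

\begin{proof}
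Suppose it has one. By Lemma \ref{Supports}, the possible supports are:
\[ \{2\},\quad\{1,2\},\quad\{1,2,3\},\quad\{0,1,2,3,4\}. \]
Call an element \emph{long} if its chain meets all five levels. Each edge block contains exactly five long edges, and each vertex block contains exactly four long vertices.

In each path, the chains match the fourteen edges to fourteen distinct vertices. We call the remaining vertex $\rho$ the \emph{root}. The edge $e_j$ must be matched to $j$ if $j<\rho$, and to $j+1$ if $j\geq\rho$. A root forms a chain by itself, whereas five vertices of each vertex block lie on chains meeting $\cE_3$. Hence a vertex block contains at most one root. In particular, at most one path has $\rho=8$.

We claim that in a path with $\rho\neq8$, at most one of the vertices $7$ and $9$ is long. This is clear if $\rho\in\{7,9\}$. If $\rho\leq6$, then $e_1,\dots,e_5$ are matched to the five non-root vertices of the block $\{1,\dots,6\}$, so four of these edges are long. Since $S$ contains five long edges, exactly one of $e_6$ and $e_8$ is long. These two edges are matched to $7$ and $9$. The case $\rho\geq10$ follows by reversing the path.

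Altogether, at most $5+2=7$ of the vertices numbered $7$ or $9$ are long. But these vertices form two vertex blocks, so eight of them are long.
\end{proof}

\begin{prop}
There is a normalized matching poset $\tilde\cE$ which has a nesting and a free action of $\bZ_2$ such that $\tilde\cE/\bZ_2\simeq\cE$.
\end{prop}

\begin{proof}
Take two copies of the paths and blocks above, and mark the second copy with primes. In each of the six pairs of corresponding paths, exchange $e_8$ and $e_8'$ between the blocks $S$ and $S'$. Build $\tilde\cE$ from these blocks as before. It is a normalized matching poset, and exchanging the two copies is a free involution with quotient $\cE$.

In a pair of paths, take the roots to be $1$ and $15'$. The four edge blocks are then matched to the sets:
\[ \{2,\dots,7,8'\},\quad\{8,10,\dots,15\},\quad\{1',\dots,6',9\},\quad\{7',9',\dots,14'\}. \]
Declare $1,2,14,15$ and their primed copies to be short, together with either $\{7,7'\}$ or $\{8',9'\}$, and declare the other vertices long. In both cases, each displayed set has five long vertices. Exchanging the two paths gives a third choice, with $\{8,9\}$ in place of $\{8',9'\}$.

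Use each of the three choices in two of the six pairs. Then every vertex block has four long vertices and at most one root, and the roots are short. In each vertex block, match the four long vertices and one further non-root vertex to the five elements above them. Extend the chains through the long vertices to the top and bottom levels. The result is a nesting.
\end{proof}

If we give up unimodality, four levels are enough.

\begin{prop}
There is a normalized matching poset with rank numbers $(6,9,6,9)$ which has no nesting.
\end{prop}

\begin{proof}
Let $\cP_2=\{m_1,\dots,m_6\}$, and let $\cP_1$ consist of the entries of the array:
\[ \begin{matrix} x_1&x_{12}&x_2\\ x_3&x_{34}&x_4\\ x_5&x_{56}&x_6\end{matrix} \]
where $x_i$ is covered by $m_i$, and $x_{ij}$ is covered by $m_i$ and $m_j$. For each column, put two elements of $\cP_0$ below all three of its entries. For each of the pairs $\{m_2,m_3\}$, $\{m_4,m_5\}$ and $\{m_6,m_1\}$, put three elements of $\cP_3$ above both members. This is a normalized matching poset by Remark \ref{Examples}.

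A nesting would consist of six maximal chains and three chains with support $\{1,3\}$. The upper ends of these three chains lie in three different triples of $\cP_3$. Their lower ends occupy each row and each column of the array once. By shifting the indices by a multiple of two modulo six, we may assume that the lower ends are $\{x_{12},x_4,x_5\}$ or $\{x_{12},x_3,x_6\}$. In the first case, two of the three chains end in the triple above $\{m_4,m_5\}$. In the second case, none of them does. Both are impossible.
\end{proof}

\section{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
(1) Let $\cP$ be a normalized matching poset whose rank numbers $p_0\leq\dots\leq p_k\geq\dots\geq p_r$ are not interlaced. If they are weakly increasing, we obtain a nesting by matching each level into the next.

We first treat the case $p_0=p_r$, by induction on $r$. We may assume that $p_k>p_0$. Let $w$ be the least element of $\cL\cap\cR$ which is larger than $p_0$, and let $s$ and $t$ be the first and last indices with $p_s=p_t=w$. Then $0<s\leq t<r$. Since the sequence is not interlaced, $\cL$ and $\cR$ cannot both meet the open interval $(p_0,w)$. Passing to the dual poset if necessary, we may assume that $\cR$ does not. Thus:
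\[ p_{t+1}=\dots=p_r=p_0. \]
The sequence $(p_s,\dots,p_t)$ is not interlaced, so by induction $\cP_s\cup\dots\cup\cP_t$ has a nesting. By Lemma \ref{Supports}, the chain through any $x\in\cP_s$ ends at an element $\beta(x)\in\cP_t$, and $\beta$ is a bijection.

Let $\cQ$ be the poset with levels $\cP_0,\dots,\cP_s,\cP_{t+1}$, where the order up to $\cP_s$ is unchanged, and $y\in\cP_{t+1}$ covers $x\in\cP_s$ if $y>\beta(x)$. Proposition \ref{OneSided} gives a nesting of $\cQ$, all of whose chains meet $\cP_s$. In these chains, replace each $x\in\cP_s$ by its chain from $x$ to $\beta(x)$. Continue those which reach $\cP_{t+1}$ up to $\cP_r$ along perfect matchings. The resulting supports are totally ordered and contain $\{s,\dots,t\}$. Adding the remaining chains of $\cP_s\cup\dots\cup\cP_t$, we obtain a nesting of $\cP$.

For the general case, we may assume by duality that $p_0<p_r$, and also that $p_r<p_k$. Choose $i<k$ such that $p_i\leq p_r<p_{i+1}$. Delete the levels below $\cP_i$, and add $p_r-p_i$ new elements to $\cP_i$, each covered by all of $\cP_{i+1}$. This preserves the normalized matching property. The new rank numbers $(p_r,p_{i+1},\dots,p_r)$ are not interlaced, because the terms larger than $p_r$ have not changed. So there is a nesting, and each of its chains which meets the bottom level meets every level. Remove the new elements, and extend the chains downward along matchings of $\cP_j$ into $\cP_{j+1}$ for $j<i$. The affected chains now have supports $\{j,\dots,r\}$ with $j\leq i+1$, and these contain all the other supports. This is a nesting of $\cP$.

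(2) Choose $u\in\cL$ and $v\in\cR$ as in the definition of an interlaced sequence, with $|u-v|$ as small as possible. No term lies strictly between them, since it could replace one of them. Reversing the sequence if necessary, we may assume that $v<u$. Since $v\notin\cL$ and $u\notin\cR$, the set $\{0,\dots,r\}$ splits into five consecutive non-empty intervals $I_0,\dots,I_4$, on which we have, respectively:
\[ q_i<v,\qquad q_i=u,\qquad q_i>u,\qquad q_i=v,\qquad q_i<v. \]
Let $\cE^+$ be the poset of rank $r$ whose $i$-th level is a copy of $\cE_g$ for $i\in I_g$. Consecutive levels are joined by the identity matching if their indices lie in the same interval, and as in $\cE$ otherwise. This is a normalized matching poset. Let $M=\max_iq_i$, and fix an integer:
\[ h>(r+1)\Big(4M+\sum_{i=0}^rq_i\Big). \]
Take $h$ disjoint copies of $\cE^+$. Add $q_i$ new elements to level $i$ for each $i$, and join each new element to every element of the adjacent levels. The resulting poset $\cP$ has rank numbers:
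\[ p_i=hn_g+q_i\quad\text{for }i\in I_g. \]
Since $h>M$ and $n_0=n_4<n_3<n_1<n_2$, these are ordered in the same way as the $q_i$.

Let us check the normalized matching property for a non-empty set $X\subset\cP_i$. If $X$ contains a new element, then $N(X)=\cP_{i+1}$. Otherwise, $X$ makes up some fraction $\theta\geq|X|/p_i$ of the old elements of $\cP_i$. Then $N(X)$ contains at least the same fraction of the old elements of $\cP_{i+1}$, and all of the new ones. Hence $|N(X)|\geq\theta p_{i+1}$, as required.

Suppose that $\cP$ has a nesting, numbered as in Lemma \ref{Supports}. Call chain number $t$ \emph{exceptional} if it contains a new element, or if $hn_g<t\leq hn_g+M$ for some $g$. There are at most $4M+\sum_iq_i$ exceptional chains, each with at most $r+1$ elements. So some copy of $\cE^+$ meets none of them. The chains which meet this copy are saturated and contain no new elements, so they lie entirely inside it. If such a chain has number $t$, then its support is the union of the intervals $I_g$ with $hn_g\geq t$. Contracting the identity matchings therefore gives a nesting of $\cE$, which contradicts Proposition \ref{Counter}.

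Finally, in an interlaced sequence the two ends, the peak, $u$ and $v$ occupy five different positions, so $r\geq4$. For each $r\geq4$, the sequence $(1,\dots,1,3,4,2,1)$ with $r+1$ terms is interlaced. This proves the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} R. Aharoni and P. Haxell, \emph{Hall's theorem for hypergraphs}, J. Graph Theory 35 (2000), 83--88.

\bibitem{A} I. Anderson, \emph{Some problems in combinatorial number theory}, Ph.D. thesis, University of Nottingham, 1967.

\bibitem{BW} A. Bj\"orner and M. L. Wachs, \emph{Shellable nonpure complexes and posets II}, Trans. Amer. Math. Soc. 349 (1997), 3945--3975.

\bibitem{BWW} A. Bj\"orner, M. L. Wachs and V. Welker, \emph{Poset fiber theorems}, Trans. Amer. Math. Soc. 357 (2005), 1877--1899.

\bibitem{D} V. Dhand, \emph{Symmetric chain decomposition of necklace posets}, Electron. J. Combin. 19 (2012), P26.

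\bibitem{ENSST} E. G. Escamilla, A. C. Nicolae, P. R. Salerno, S. Shahriari and J. O. Tirrell, \emph{On nested chain decompositions of normalized matching posets of rank 3}, Order 28 (2011), 357--373.

\bibitem{G1} J. R. Griggs, \emph{Sufficient conditions for a symmetric chain order}, SIAM J. Appl. Math. 32 (1977), 807--809.

\bibitem{G2} J. R. Griggs, \emph{Problems on chain partitions}, Discrete Math. 72 (1988), 157--162.

\bibitem{GKS} J. R. Griggs, C. E. Killian and C. D. Savage, \emph{Venn diagrams and symmetric chain decompositions in the Boolean lattice}, Electron. J. Combin. 11 (2004), R2.

\bibitem{HLS} T. Hsu, M. J. Logan and S. Shahriari, \emph{Methods for nesting rank 3 normalized matching rank-unimodal posets}, Discrete Math. 309 (2009), 521--531.

\bibitem{J} K. K. Jordan, \emph{The necklace poset is a symmetric chain order}, J. Combin. Theory Ser. A 117 (2010), 625--641.

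\bibitem{Kl} D. J. Kleitman, \emph{On an extremal property of antichains in partial orders. The LYM property and some of its implications and applications}, in: Combinatorics (M. Hall and J. H. van Lint, eds.), Mathematical Centre, Amsterdam, 1974.

\bibitem{M} R. Meshulam, \emph{The clique complex and hypergraph matching}, Combinatorica 21 (2001), 89--94.

\bibitem{W} Y. Wang, \emph{Nested chain partitions of LYM posets}, Discrete Appl. Math. 145 (2005), 493--497.

\end{thebibliography}

\end{document}
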